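# Sharper exponents on both sides of the dichotomy for Hörmander-type operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guo, Wang and Zhang proved that positive-definite Hörmander operators satisfying Bourgain's condition are bounded on $L^p$ for $p>2+2.5921/n+O(n^{-2})$. We lower $2.5921$ to $2.528$. Given the Kakeya maximal estimate for straight lines, we lower it to $2.438$. When Bourgain's condition fails, we show that boundedness fails for every $p<(10n-2)/(5n-6)$.

## 1. Introduction

Let $n\ge3$, $d=n-1$ and $\mathbf x=(x,t)\in\mathbb R^d\times\mathbb R$. Consider
$$T^\lambda f(\mathbf x)=\int_{\mathbb R^d} e^{i\lambda\phi(\mathbf x/\lambda;\xi)}a(\mathbf x/\lambda;\xi)f(\xi)\,d\xi ,$$
where $a$ is smooth and compactly supported in the domain of the smooth phase $\phi$.

Hörmander's condition (H1) says that $\partial_{\mathbf x}\partial_\xi\phi$ has rank $d$. The sets $\gamma_{v,\xi}=\{\mathbf x:\partial_\xi\phi(\mathbf x;\xi)=v\}$ are then curves. Let $\mathcal A$ be the matrix $\partial_\xi^2\phi(\cdot\,;\xi)$ along such a curve. Condition (H2) says that $\mathcal A'$ is invertible, and (H2⁺) says that it is definite. *Bourgain's condition* says that $\mathcal A''$ is a scalar multiple of $\mathcal A'$ [GWZ, Theorem 2.1]. It does not depend on the coordinates in $\mathbf x$ or on the parametrisation of the curve.

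The question is when, uniformly in $\lambda\geq 1$,
$$\|T^\lambda f\|_p\lesssim\|f\|_p. \tag{1}$$

**Previous results.** Under (H1) and (H2⁺) alone, the sharp range is $p>2+\frac8{3n}+O(n^{-2})$, by Guth, Hickman and Iliopoulou [GHI]. Guo, Wang and Zhang [GWZ] conjectured the range $p>\frac{2n}{n-1}$ under Bourgain's condition, and proved the following dichotomy.

* If (H2⁺) and Bourgain's condition hold, then (1) holds for $p>2+\frac{2.5921}{n}+O(n^{-2})$.
* If Bourgain's condition fails, then (1) fails for $p<\frac{2(2n^2+n-1)}{2n^2-n-2}$. This extends [B].

These are the best results I know for general phases.

More is known when the curves are straight lines. Wang and Wu [WW] obtained the constant $28/11=2.545\ldots$ for the extension operator. X. Wang [XW] combined their method with multilinear Kakeya estimates.

A recent manuscript of OpenAI [O] gives a proof of the Euclidean local smoothing conjecture in all dimensions. That statement implies the Bochner–Riesz conjecture, restriction for the paraboloid, and the Kakeya maximal conjecture (see [T]). These Euclidean statements do not cover the class in [GWZ]: Nadjimzadah [N] found phases satisfying Bourgain's condition whose curves cannot be straightened.

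**New results.**

**Theorem 1.** There is an absolute constant $n_0$ with the following property. Let $n\ge n_0$, and let $\phi$ satisfy (H1), (H2⁺) and Bourgain's condition on its domain. Then (1) holds for
$$p\ge 2+\frac{2.528}{n}.$$

**Theorem 2.** Assume the Kakeya maximal estimate for straight tubes, stated as (KM) in §3. Then Theorem 1 holds with $2.438$ in place of $2.528$.

**Theorem 3.** Let $n\ge3$, and let $\phi$ satisfy (H1) and (H2). If Bourgain's condition fails at a point of $\operatorname{supp}a$, then even $\|T^\lambda f\|_p\lesssim\|f\|_\infty$ fails for
$$p<\frac{10n-2}{5n-6}.$$

Theorems 1 and 3 are unconditional. Hypothesis (KM) follows from [O], which I have not checked. Like the positive result of [GWZ], Theorems 1 and 2 are asymptotic in $n$. I have not computed $n_0$, and the conjectured constant $2$ is not reached. Theorem 3 widens the gap above $\frac{2n}{n-1}$ from order $n^{-3}$ to order $n^{-2}$. For $n=3$ it replaces $40/13$ by $28/9$.

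**Method.** Wang and Wu deduce restriction estimates from two-ends Kakeya estimates. To reach the constant $4/(2-\kappa)$, they need a multiplicity bound of roughly $\delta^{-\kappa n}\ell^{-(1-\kappa)n/2}$ for shadings of density $\ell$. We show that the weaker bound $\delta^{-\kappa n}\ell^{-n/2}$ suffices.

The new step is to use refined decoupling only transversally to a $k$-plane spanned by broad directions, and Loomis–Whitney along that plane (§§4–5). The weaker Kakeya bound can be proved for curves by polynomial partitioning (§3).

## 2. Conventions and cited tools

In §§2–5 we normalise as in [GHI, §4]: $\partial_x\partial_\xi\phi$ and $\partial_t\partial_\xi^2\phi$ are close to the identity, and $\partial_x\partial^2_\xi\phi$ is small. Call such a phase *admissible* if it satisfies Bourgain's condition everywhere. Implicit constants may depend on $n$ and on bounds for finitely many derivatives. An *absolute* constant does not depend on $n$.

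The curves are graphs $x=\gamma_{v,\xi}(t)$ with bounded velocity. Admissibility is preserved by translation, by dilation of a small ball, and by parabolic rescaling about a curve $\gamma_0=\gamma_{v_0,\xi_0}$:
$$\tilde\phi=\tau^{-2}\big[\phi(\gamma_0(t)+\tau x,t;\xi_0+\tau\xi)-\phi(\gamma_0(t)+\tau x,t;\xi_0)-\tau v_0\cdot\xi\big]. \tag{2}$$

A *$\delta$-tube* is a set $\{|t|\le1,\ |x-\gamma_{v,\xi}(t)|\le\delta\}$. A family of tubes is *separated* if its frequencies $\xi$ are $\delta$-separated. The normalisation gives:

**(T0)** If two tubes share two points whose times differ by at least $s$, then their parameters $(v,\xi)$ differ by $O(\delta/s)$.

Below, "variety" means transverse complete intersection, and $N_\varrho$ denotes the $\varrho$-neighbourhood.

**(T1) Partitioning** ([G2, §8.1]; see also [HRZ]). Let $F\ge0$ be integrable with bounded support in $N_\varrho(Z)$, where $Z$ is a variety of dimension $m\ge1$. For every large $D$, one of the following holds.

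* There is a polynomial $P$ of degree $O(D)$ and a collection of components $O$ of $\{P\neq0\}$ such that the sets $O\setminus N_\varrho(\{P=0\})$ together carry $\gtrsim\int F$, and each carries $\lesssim D^{-m}\int F$. These constants depend only on $n$ and $\deg Z$.
* There is a variety $Z'$ of dimension $m-1$ and degree $O_D(1)$ whose $O(\varrho)$-neighbourhood carries $\gtrsim_D\int F$.

**(T2) Nested Wolff axiom** ([GWZ, Theorem 6.2], with concentric balls and all thicknesses $\delta$). Let $\phi$ be admissible and $1\ge\rho_1\ge\dots\ge\rho_J\ge\delta$. Let $Z_j$ be varieties of codimension $j$ and bounded degree. Suppose every tube of a separated family meets $B((x_0,t_0),C\rho_J)$, and for each $j$ its core lies in $N_{C\delta}(Z_j)$ for $|t-t_0|\le\rho_j/2$. Then the number of tubes is
$$\lesssim_\epsilon\delta^{-d-\epsilon}\prod_j(\delta/\rho_j).$$

**(T3) Refined decoupling** [GIOW, Theorem 4.2]. Let $\Phi_T$ be wave packets for the paraboloid in $\mathbb R^{m+1}$, on tubes of radius $L$ and length $L^2$, with comparable $L^{p_m}$ norms, where $p_m=2+4/m$. Let $Y$ be a union of $L$-cubes, each meeting at most $M$ tubes. Then
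$$\Big\|\sum\Phi_T\Big\|_{L^{p_m}(Y)}\lesssim_\epsilon L^\epsilon M^{1/2-1/p_m}\Big(\sum\|\Phi_T\|_{p_m}^{p_m}\Big)^{1/p_m}.$$

**(T4) Wave packets** [GHI, §5]. On a ball $B_r$ with $r\le\lambda$ we have $\int_{B_r}|T^\lambda f|^2\lesssim r\|f\|_2^2$. There is an almost orthogonal decomposition $f=\sum f_T$, with each $f_T$ supported in an $r^{-1/2}$-cap. On $B_r$, the function $T^\lambda f_T$ decays rapidly outside the $r^{1/2+\epsilon}$-neighbourhood $T$ of a curve dilated by $\lambda$. This decay persists when $f_T$ is multiplied by a cutoff that is smooth at a scale at least $r^{-1/2}$.

**(T5) Broad to linear.** Let $\{\psi_\tau\}$ be a smooth partition of unity into $K^{-1}$-caps. Let $\mathbf x$ range over the centres of a boundedly overlapping cover by $K^2$-balls, and put $u^*(\mathbf x)=\sup_{B(\mathbf x,K^2)}|u|$. Define
$$\mathrm{Br}_Af(\mathbf x)=\min_{V_1,\dots,V_A}\max_\tau\,(T^\lambda(f\psi_\tau))^*(\mathbf x).$$
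Here the $V_a$ are $(k-1)$-dimensional subspaces. The maximum is over caps all of whose curve directions at $\mathbf x$ make an angle $>1/K$ with every $V_a$. Directly from the definition,
$$\mathrm{Br}_{A+A'}(f+g)\le \mathrm{Br}_Af+\mathrm{Br}_{A'}g. \tag{3}$$
Let $2+\frac4{2n-k}\le p\le2+\frac2{k-2}$. Suppose that for every $\epsilon>0$ there are $A,C$ such that
$$\sum_{\mathbf x\in B_R}\mathrm{Br}_Af(\mathbf x)^p\lesssim K^CR^\epsilon\|f\|_p^p$$
for all admissible phases, all $K$ and all $R\le\lambda$. Then (1) holds for admissible phases at every exponent greater than $p$.

This is [GHI, Proposition 11.1 and §12]. The changes of variables in that proof preserve Bourgain's condition, and it is used in this way in [GWZ, §4.2].

## 3. Two-ends estimates for curved tubes

A *shading* assigns to each tube a measurable set $Y(T)\subset T$. It is *$\ell$-dense* if $|Y(T)|\ge\ell|T|$. It is *$(\eta,M)$-two-ends* if each time interval of length $\eta$ carries at most a fraction $1/M$ of each $Y(T)$. Put
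$$\mu(\mathbb T,Y)=\sum_{T\in\mathbb T}|T|\Big/\Big|\bigcup_{T\in\mathbb T} Y(T)\Big|.$$

**(KM)** In every dimension, separated straight tubes with an $\ell$-dense shading satisfy $\mu\lesssim_\epsilon\delta^{-\epsilon}\ell^{-n}$.

Let $\mathrm K(\alpha,\beta)$ be the following statement. There are an absolute constant $C_0$, and constants $C,M$ depending on $n$, such that
$$\mu\lesssim\eta^{-C}(\delta\ell)^{-C_0}\,\delta^{-\alpha n}\ell^{-\beta n}$$
for all admissible phases and all separated families with an $\ell$-dense, $(\eta,M)$-two-ends shading.

**Lemma 4.** $\mathrm K(\frac12,0)$ holds.

*Proof.* Take $M=2$. At least half of the pairs in $Y(T)\times Y(T)$ have times differing by at least $\eta/2$. By (T0), such a pair lies in $O(\eta^{-d})$ tubes. Hence
$$\#\mathbb T\,(\ell\delta^d)^2\lesssim\eta^{-d}\Big|\bigcup Y(T)\Big|^2.$$
Now use $\#\mathbb T\lesssim\delta^{-d}$. ∎

The next proposition adapts the multiscale partitioning of [HRZ] and [Z]. We stop the partitioning early and finish by counting pairs.

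**Proposition 5.** Let $\ell=\delta^l$ with $0\le l\le\frac12$, and let $\tau=\delta^\sigma$ with $\frac1{10}\le\sigma\le\frac12$. Let $(\mathbb T,Y)$ be separated and $\ell$-dense. Suppose that $\mu(\mathbb T',Y')\le\nu$ whenever the parameters of $\mathbb T'\subset\mathbb T$ lie in a $\tau$-cube and each $Y'(T)\subset Y(T)$ has at least half the measure of $Y(T)$. Then, with an absolute constant $C$,
$$\mu(\mathbb T,Y)^2\lesssim\nu\,\delta^{-C}\,\delta^{-n\left(\frac{1+l}2+\frac{\sigma^2}{2(1-l)}\right)}.$$

*Proof.* Take $\epsilon>0$ very small in terms of $n$, and assume $\delta$ is small. In this proof $\lessapprox$ hides factors $\delta^{-O_n(\epsilon)}$.

*Step 1: narrow multiplicity.* Divide $\mathbb T$ into groups according to a grid of $\tau$-cubes in parameter space. For one group $\mathbb G$, let
$$\Omega=\Big\{\sum_{T\in\mathbb G}1_{Y(T)}>2\nu\Big\},\qquad\text{so that}\qquad |\Omega|\le\frac1{2\nu}\sum_{T\in\mathbb G}|T|.$$
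By hypothesis, the tubes with at least half of $Y(T)$ in $\Omega$ have total volume at most $\nu|\Omega|$. So they form at most half of $\mathbb G$. Delete them, and delete $\Omega$ from the other shadings of $\mathbb G$. Each group now has pointwise multiplicity at most $2\nu$.

*Step 2: a selection rule.* For the current configuration put
$$I=\sum|Y(T)|,\qquad E=\bigcup Y(T),\qquad s=I\Big/\sum|T|,\qquad \bar\mu=I/|E|.$$
At present $s\gtrsim\ell$ and $\bar\mu\gtrsim\ell\mu$, where $\mu$ refers to the original configuration.

Suppose disjoint sets $O$ together carry at least $cI$, and each shading meets at most $D'$ of them. Restrict the shadings to $O$, drop the tubes with null shading, and mark the resulting quantities by a subscript $O$. Summing over $O$ shows that some $O$ with $I_O>0$ satisfies
$$\frac{I_O}I\ge\frac c2\Big(\frac{\#\mathbb T_O}{D'\,\#\mathbb T}+\frac{|E_O|}{|E|}\Big). \tag{4}$$
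Passing to this $O$ multiplies $s$ by at least $c/(2D')$, and $\bar\mu$ by at least $c/2$.

First apply this rule to time intervals of length $\delta^\epsilon$. On the selected interval, each core is within $\delta$ of a polynomial curve of degree $O(1/\epsilon)$.

*Step 3: partitioning.* Start with $Z_0=\mathbb R^n$ and $\rho_0=1$. Repeatedly apply (T1) to $\sum1_{Y(T)}$, with $3\delta\le\varrho\lesssim\delta$. In each dimension choose the constant $D$ so large that the constants lost in a cellular step are at most $D^\epsilon$.

*Cellular step in dimension $m$.* By Bézout's theorem each tube meets $O(D)$ of the sets in (T1). Apply (4). This divides $s$ by at most $D^{1+\epsilon}$ and $\bar\mu$ by at most $D^\epsilon$. Since $I_O\lesssim D^{-m}I$, it divides $\#\mathbb T$ by at least $D^{m-2}$.

*The $j$-th algebraic step.* Restrict the shadings to the neighbourhood of the new variety $Z_j$. For each tube, the times at which its polynomial core is within $C\delta$ of $Z_j$ form $O(1)$ intervals. For $\mathbf x\in Y(T)$, let $\rho(\mathbf x,T)$ be the distance from the time of $\mathbf x$ to the complement of these intervals.

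Delete the points with $\rho(\mathbf x,T)<cs$. For small $c$ this costs at most half of $I$. Then pigeonhole a dyadic $\rho_j$ such that
$$\rho_j\le\min(\rho(\mathbf x,T),\rho_{j-1})<2\rho_j.$$
Each shading now meets $O(1)$ grid cubes of side $\rho_j/2$. Select one cube by (4). The whole step costs a factor $O(\log(1/\delta))$ in $s$ and in $\bar\mu$. The remaining tubes satisfy the hypothesis of (T2) for $Z_1,\dots,Z_j$.

Let $\Pi$ be the product of the numbers $D$ over the cellular steps so far. Define $z$ by $\ell/\Pi=\delta^{1-z}$. Then $z$ decreases from $z_0=1-l$, and we stop as soon as $z\le\sigma$. Throughout,
$$s\gtrapprox\delta^{1-z},\qquad\bar\mu\gtrapprox\ell\mu .$$
The dimension never reaches $0$, since that would force $s\lesssim\delta$.

*Step 4: the number of surviving tubes.* Let $z_1\ge\dots\ge z_J$ be the values of $z$ at the algebraic steps, and put $z_{J+1}=\sigma$. Then $\rho_j\gtrapprox\delta^{1-z_j}$. Set $h(z)=1-j/n$ on $(z_{j+1},z_j]$. Let $\delta^{-nw}$ be the final number of tubes, and define
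$$Q(z)=w-\frac Cn+\int_\sigma^zh .$$
Apply (T2) after the $j$-th algebraic step, and count the decrease in the later cellular steps. For a suitable absolute $C$ this gives
$$Q(z_j)\le1-\frac1n\sum_{i=1}^jz_i\qquad(0\le j\le J).$$
For $z\in(z_{j+1},z_j]$ we have
$$\frac1n\sum_{i=1}^jz_i=z(1-h(z))+\int_z^{z_0}(1-h)=z_0-zh(z)-Q(z_0)+Q(z).$$
Since $Q(z)\le Q(z_j)$ and $Q(z_0)\le1$, it follows that
$$2Q(z)\le1+l+zQ'(z).$$
Thus $\big(Q(z)-\frac{1+l}2\big)/z^2$ is nondecreasing. At $z_0$ it is at most $\frac1{2(1-l)}$. Hence
$$w\le\frac{1+l}2+\frac{\sigma^2}{2(1-l)}+\frac Cn .$$

*Step 5: counting pairs.* In the final configuration $s\gtrapprox\delta/\tau$. Tubes with $|Y(T)|\ge s|T|/2$ carry at least half of $I$. For each of them, at least half of the pairs in $Y(T)\times Y(T)$ have times differing by $\gtrsim s$. By (T0) and Step 1, such a pair lies in $\lessapprox\nu$ shadings.

Cauchy–Schwarz gives $I^2/\#\mathbb T\lessapprox\nu|E|^2$. Therefore $(\ell\mu)^2\lessapprox\nu\delta^{-nw}$. ∎

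**Corollary 6.** $\mathrm K(0.41768,\frac12)$ holds.

*Proof.* Suppose $\mathrm K(\alpha,\beta)$ holds, with $\frac25\le\alpha\le\frac12$ and $\beta\geq0$. Double $M$. For $l\le\frac12$, the rescaling (2) lets us take
$$\nu\lesssim\eta^{-C}\delta^{-2C_0}\delta^{-n(\alpha(1-\sigma)+\beta l)}$$
in Proposition 5. The choice $\sigma=\alpha(1-l)$ gives the bound required in $\mathrm K(\alpha',\beta')$, where
$$\alpha'=\frac14+\frac\alpha2-\frac{\alpha^2}4,\qquad\beta'=\frac14+\frac{\alpha^2}4+\frac\beta2 .$$
For $l>\frac12$ the same bound follows from Lemma 4, because $\alpha'+\beta'/2\ge\frac12$.

Starting from $(\frac12,0)$, three iterations give
$$\Big(\frac7{16},\frac5{16}\Big),\qquad\Big(\frac{431}{1024},\frac{465}{1024}\Big),\qquad(0.416160\ldots,\ 0.521339\ldots).$$
Take the geometric mean of the last two estimates with weights $0.32$ and $0.68$. The result has $\alpha<0.41768$ and $\beta<\frac12$. ∎

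For Theorem 2 we need a straightening lemma. The version with error $O(\tau^2)$ is due to Nadjimzadah [N].

**Lemma 7.** Let $\phi$ be admissible. Near each curve $\gamma_{v_0,\xi_0}$ there are uniformly bi-Lipschitz coordinates with the following property. If $|(v,\xi)-(v_0,\xi_0)|\le\tau\ll1$, then $\gamma_{v,\xi}$ lies within $O(\tau^3)$ of a line whose slope is a bi-Lipschitz function of $\xi$ alone.

*Proof.* Translate so that $\xi_0=0$, and subtract $\phi(\mathbf x;0)+v_0\cdot\xi$ from the phase. By Bourgain's condition, $\mathcal A=A_0+c(t)B$ along the central curve, with $B$ positive definite. Subtracting a quadratic form in $\xi$ and changing $\xi$ linearly, we may assume $A_0=0$ and $B=\mathrm{Id}$.

Use $x=\partial_\xi\phi(\mathbf x;0)$ and $t=\frac1d\operatorname{tr}\partial^2_\xi\phi(\mathbf x;0)$ as coordinates. Then
$$\partial_\xi\phi=x+t\xi+D(t)[x]\xi+\tfrac12C(t)[\xi]\xi+O(|(x,\xi)|^3).$$
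Here $D(t)[x]$ is a trace-free symmetric matrix, linear in $x$, and $C(t)$ is a symmetric 3-tensor. Along $\gamma_{v,\xi}$,
$$\mathcal A=t\,\mathrm{Id}+D(t)[v-t\xi]+C(t)[\xi]+O(\tau^2).$$
To first order in $(v,\xi)$, Bourgain's condition therefore says that
$$\partial_t^2\big(D(t)[v-t\xi]+C(t)[\xi]\big)\in\mathbb R\,\mathrm{Id}.$$

Taking $\xi=0$ gives $D=D_0+tD_1$. Then $\frac12C''(t)[\xi]=D_1[\xi]+(b(t)\cdot\xi)\mathrm{Id}$ for some vector $b(t)$. The tensor $\frac12C'''_{ijk}=b_i'\delta_{jk}$ is symmetric and $d\ge2$, so $b'=0$. Hence $S=\frac12C''$ is a constant symmetric tensor.

Use $t(1-b\cdot x)$ as the new time. The expansion now holds with $D=D_0+tS$ and $C=C_0+tC_1+t^2S$. Solving $\partial_\xi\phi=v$ for $x$ gives
$$x-\tfrac12S[x]x=c(v,\xi)+t\big(-\xi+D_0[\xi]\xi-\tfrac12C_1[\xi]\xi\big)+O(\tau^3),$$
with $c(v,\xi)$ independent of $t$. Take the left side as the new spatial coordinate. ∎

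**Corollary 8.** (KM) implies $\mathrm K(\kappa_*,\frac12)$, where $\kappa_*=\frac{3+2\sqrt3}{18}=0.35911\ldots$

*Proof.* Let $l\le1-2\kappa_*$, and take $\sigma=\frac13$. By Lemma 7 and (KM), we may take $\nu\lesssim\delta^{-1}\ell^{-n}$. Proposition 5 gives
$$\mu\lesssim\delta^{-C}\,\ell^{-n/2}\,\delta^{-n\left(\frac{1+l}4+\frac1{36(1-l)}\right)}.$$
The expression in brackets increases with $l$, and equals $\kappa_*$ at $l=1-2\kappa_*$. For larger $l$, Lemma 4 suffices. ∎

## 4. Two multiscale estimates

Fix a small $\epsilon$ with $\frac1{2\epsilon}\in\mathbb N$. Let $R$ be large, and assume as we may that $R$ is at most a small constant times $\lambda$. Put
$$L=R^\epsilon,\qquad\Theta=L^\epsilon,\qquad r_i=L^i,\qquad i_0=20,\qquad i_1=\tfrac1{2\epsilon}-20 .$$
Changing $R$ by a bounded factor, we may assume that $L$ is an integer.

In §§4–5, $A\lessapprox B$ means $A\lesssim_\epsilon\Theta^CB$, and $A\preceq B$ means $A\lesssim_\epsilon L^CB$. In both, $C$ depends only on $n$. Thus a chain of $O(1/\epsilon)$ inequalities $\lessapprox$ gives one inequality $\preceq$. We omit errors that are smaller than any power of $R$ times the $L^2$ norm of the data.

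Fix $2\le k<n$, and put $m=n-k$ and $q=\frac{m+2}2$. The first lemma is a cylindrical form of the weighted inequality of Carbery, Iliopoulou and Wang [CIW].

**Lemma 9.** Let $\Phi=\sum_\theta\Phi_\theta$ on $\mathbb R^n$. Suppose $\widehat{\Phi_\theta}$ is supported within $O(L^{-2})$ of an $L^{-1}$-cap $\theta$ of an elliptic paraboloid, and the caps overlap boundedly. Let $T_\theta$ be the tube centred at $0$ and normal to $\theta$, with radius $\Theta L$ and length $\Theta L^2$. Let $0\le w\le R$ be invariant under translation by a subspace $W_0\subset\mathbb R^d$ of codimension $m$. Then
$$\int|\Phi|^2w\lessapprox\sum_\theta\int|\Phi_\theta(\mathbf x)|^2\Big(\frac1{|T_\theta|}\int_{\mathbf x+T_\theta}w^q\Big)^{1/q}d\mathbf x .$$

*Proof.* First work in $\mathbb R^{m+1}$ with $W_0=0$. Sort the wave packets into logarithmically many classes on which $\|\Phi_T\|_{p_m}$ and $\int_{2T}w^q$ are essentially constant. For one class, let $Y_M$ be the union of the $L$-cubes meeting about $M$ tubes. Since $\frac1q=1-\frac2{p_m}$, Hölder's inequality and (T3) give
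$$\int_{Y_M}\Big|\sum\Phi_T\Big|^2w\lessapprox\Big(M\int_{Y_M}w^q\Big)^{1/q}\Big(\sum\|\Phi_T\|_{p_m}^{p_m}\Big)^{2/p_m}.$$
We have $M\int_{Y_M}w^q\lesssim\sum_T\int_{2T}w^q$. Bernstein's inequality gives $\|\Phi_T\|_{p_m}^2\lessapprox|T|^{-1/q}\|\Phi_T\|_2^2$. The right side is therefore
$$\lessapprox\sum_T\|\Phi_T\|_2^2\Big(\frac1{|T|}\int_{2T}w^q\Big)^{1/q}.$$
This proves the case $W_0=0$.

In general, choose linear coordinates $x=(y,z)$, with dual variables $(\eta,\zeta)$, such that $W_0=\{y=0\}$ and the paraboloid is the graph of $|\eta|^2+|\zeta|^2$. Take the Fourier transform in $z$. For each fixed $\zeta$, the resulting function of $(y,t)$ has Fourier support near a translate of the $m$-dimensional paraboloid. The contributing caps still overlap boundedly.

Apply the first case and integrate in $\zeta$. The weights on both sides are independent of $z$, so Plancherel's theorem finishes the proof. ∎

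Let $W\subset\mathbb R^n$ be a $k$-dimensional subspace containing a vector $(V,1)$ with $|V|\lesssim1$. Let $\pi$ be the orthogonal projection onto $W^\perp$, and put
$$\Box_i=B_W(0,r_{i+2})\times B_{W^\perp}(0,r_i).$$

**Proposition 10.** Let $X\subset B_R$. Suppose that, for $i_0\le i<i_1$ and every translate $\Box$ of $\Box_{i+1}$, the set $\pi(X\cap\Box)$ is covered by $P_i$ balls of radius $r_i$. Then
$$\int_X|T^\lambda g|^2\preceq\Big(R\prod_iP_i\Big)^{1/q}\|g\|_2^2 .$$

*Proof.* Let $\Gamma_{\mathbf x,\xi}(s)\in\mathbb R^n$ be the dilated curve of frequency $\xi$ through $\mathbf x=(x,t)$, parametrised by time. Put $X_i=X+\Theta^2\Box_i$. For a frequency cube $\tau$ of side $1/r_i$ and centre $\xi_\tau$, put $u_\tau=T^\lambda(g1_\tau)$ and
$$\omega_\tau(\mathbf x)=r_i^{-2}\big|\{s:\ |s-t|\le\Theta^2r_i^2,\ \Gamma_{\mathbf x,\xi_\tau}(s)\in X_i\}\big| .$$
We claim that, with $\theta$ ranging over the subcubes of $\tau$ of side $1/r_{i+1}$,
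$$\int|u_\tau|^2\omega_\tau^{1/q}\lessapprox(P_iL^{-m})^{1/q}\sum_{\theta\subset\tau}\int|u_\theta|^2\omega_\theta^{1/q}. \tag{5}$$

The claim implies the proposition. At level $i_0$ there are $\preceq1$ cubes, and $1_X\preceq\omega_\tau$. At level $i_1$ we have $\omega_\theta\lessapprox1_{2B_R}$. Iterating (5) and using (T4) gives
$$\int_X|T^\lambda g|^2\preceq R\Big(R^{-m/2}\prod P_i\Big)^{1/q}\|g\|_2^2.$$
This is the stated bound, since $q-\frac m2=1$.

*Local coordinates.* To prove (5), write $r=r_i$. Cover space by regions $U$ of the form
$$x=\gamma(t)+r\mathsf x,\qquad t=t_1+r^2\mathsf t,\qquad|(\mathsf x,\mathsf t)|\le\Theta L^2,$$
where $\gamma$ is a dilated curve of frequency $\xi_\tau$. We can do this so that the doubles $2U$ overlap boundedly.

Put $\xi=\xi_\tau+\zeta/r$. The function $(\partial_t+\dot\gamma\cdot\partial_x)\partial_\xi\phi(\cdot\,;\xi_\tau)$ vanishes on the curve. So Taylor's formula gives
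$$\lambda\phi(\mathbf x/\lambda;\xi)-\lambda\phi(\mathbf x/\lambda;\xi_\tau)=c(\zeta)+\mathsf x\cdot J\zeta+\mathsf t\,\mathcal Q(\zeta)+\mathcal E,$$
with $J$ invertible and $\mathcal Q$ a positive definite quadratic form.

On $|(\mathsf x,\mathsf t)|\le L^3$, the gradients of $\mathcal E$ and $\partial_\zeta\mathcal E$ in $(\mathsf x,\mathsf t)$ are $O(r^{-1}+r^2L^3/\lambda)=O(L^{-20})$. Their derivatives of order $j\ge1$ are $O(L^{-3j})$.

Multiply $u_\theta$ by $e^{-i\lambda\phi(\mathbf x/\lambda;\xi_\tau)}$ and by a smooth cutoff equal to $1$ on $U$ and supported in $2U$. By the bounds on $\mathcal E$, the result has the Fourier support required in Lemma 9, up to a negligible error. Also, curves of frequency $\xi_\theta$ stay within $O(1)$ of lines parallel to $T_\theta$ in these coordinates.

Let $W_0=W\cap\{t=0\}$. Apply Lemma 9 with
$$w(\mathbf y)^q=\sup_{z\in W_0}(1_U\omega_\tau)(\mathbf y+z).$$

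*Averaging the weight.* Fix $\mathbf x\in2U$ and write $\Gamma=\Gamma_{\mathbf x,\xi_\theta}$. In the original coordinates, the points of $\mathbf x+T_\theta$ have the form $\Gamma(t')+h$, where $|t'-t|\lesssim\Theta r_{i+1}^2$ and $h$ is horizontal with $|h|\lesssim\Theta r_{i+1}$.

Only $|z|\lesssim\Theta r_{i+2}$ matters in the supremum defining $w$. The velocities of $\Gamma$ and of the nearby curves of frequency $\xi_\tau$ differ by $O(1/r)$. Therefore
$$w(\Gamma(t')+h)^q\le r^{-2}\big|\{s:\ |s-t'|\le\Theta^2r^2,\ \Gamma(s)+h\in X+C\Theta^2\Box_i\}\big| .$$

Fix $s$. If some $h$ satisfies the last condition, then $\Gamma(s)\in X_{i+1}$. Moreover, $\pi(\Gamma(s)+h)$ then lies within $C\Theta^2r$ of
$$\pi\big(X\cap(\Gamma(s)+\Theta^2\Box_{i+1})\big).$$
Since $(V,1)\in W$, the restriction of $\pi$ to horizontal vectors has a bounded right inverse. So the proportion of such $h$ is $\lessapprox P_iL^{-m}$.

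By Fubini's theorem, the average of $w^q$ over $\mathbf x+T_\theta$ is $\lessapprox P_iL^{-m}\omega_\theta(\mathbf x)$. Summing over $U$ proves (5). ∎

The second estimate works along $W$. Its proof iterates Loomis–Whitney, as in [G1].

Let $K\le\Theta$, and let $B$ be a cube of side $RL^{-10}$. Let $e_j=(V_j,1)$ be the tangent, at the centre of $B$, to the curve of frequency $\xi_j$. Assume $|e_1\wedge\dots\wedge e_k|\gtrapprox1$, and let $W$ be the span of the $e_j$.

A *level-$i$ box* is a grid translate of
$$\Big\{\sum_j s_je_j:0\le s_j<r_{i+2}\Big\}\times[0,r_i)^m\subset W\times W^\perp .$$
A *level-$i$ fibre* is the set of level-$i$ boxes that lie in a given level-$(i+1)$ box and have a given image under $\pi$. It is a copy of $\{1,\dots,L\}^k$.

**Lemma 11.** Let $X\subset B$ lie in one level-$i_1$ box and have at most one point in each level-$i_0$ box. Suppose $X$ meets at most $F_i$ boxes of each level-$i$ fibre. If $g_j$ is supported within $O(L^{-10})$ of $\xi_j$, then
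$$\sum_{\mathbf x\in X}\prod_{j=1}^k(T^\lambda g_j)^*(\mathbf x)^{2/k}\preceq\Big(\prod_iF_i\Big)^{1/k}\prod_{j=1}^k\|g_j\|_2^{2/k}.$$

*Proof.* On a level-$i_0$ box the sum is $\lesssim\prod\|g_j\|_2^{2/k}$. We show that passing from level $i$ to level $i+1$ costs a factor $O(F_i^{1/k})$.

Decompose $g_j$ into wave packets on a ball of radius $O(r_{i+3})$ containing the level-$(i+1)$ box. This enlarges the support by $O(r_{i+3}^{-1/2})$. These enlargements sum to $O(L^{-10})$ over all levels.

The tangents of each tube are within $O(L^{-10})$ of $e_j$, so the tube lies within $r_i$ of a line parallel to $e_j$. Call a row of $L$ boxes of a fibre in direction $e_j$ a *$j$-column*. Each tube comes within $K^2$ of only $O(1)$ $j$-columns.

Let $g_{j,c}$ be the sum of the packets that come within $K^2$ of the column $c$, and let $a_j(c)=\|g_{j,c}\|_2^2$. Then $\sum_ca_j(c)\lesssim\|g_j\|_2^2$.

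On a level-$i$ box $b$, apply the level-$i$ estimate to the functions $g_{j,c_j(b)}$, where $c_j(b)$ is the $j$-column through $b$. In each fibre, Hölder's inequality and Loomis–Whitney give
$$\sum_{b\cap X\ne\emptyset}\prod_ja_j(c_j(b))^{\frac1k}\le F_i^{\frac1k}\Big(\sum_b\prod_ja_j(c_j(b))^{\frac1{k-1}}\Big)^{\frac{k-1}k}\le F_i^{\frac1k}\prod_j\Big(\sum_{c\subset\text{fibre}}a_j(c)\Big)^{\frac1k}.$$
Sum over the fibres by Hölder's inequality. ∎

## 5. From tubes to operators

**Theorem 12.** Suppose $\mathrm K(\kappa,\frac12)$ holds with absolute constant $C_0$. Let $k\geq4$ be an integer with $\kappa n+2C_0+2\le k\le n/2$. Then (1) holds for admissible phases at every exponent greater than $p=2+\frac4{2n-k}$.

*Proof.* Let $[f]_R^2$ be the supremum of the averages of $|f|^2$ over $R^{-1/2}$-caps. Let $\vartheta$ be the infimum of the $\vartheta'>0$ for which there are $A,C$ such that
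$$\sum_{\mathbf x\in B_R}\mathrm{Br}_Af(\mathbf x)^p\lesssim K^CR^{\vartheta'}\|f\|_2^2\,[f]_R^{p-2} \tag{6}$$
for all admissible phases, all $K$ and all $R\le\lambda$. The trivial bound shows that $\vartheta<\infty$.

It suffices to prove $\vartheta=0$. Indeed, let $\|f\|_p=1$. Apart from a piece whose $L^1$ norm is a large negative power of $R$, the function $f$ splits into $O(1/\epsilon)$ pieces on which $|f|$ varies by a factor at most $R^\epsilon$. Then (3) and (6) give the hypothesis of (T5).

Suppose $\vartheta>0$. Take $\epsilon$ small in terms of $\vartheta$ and $n$. Let (6) hold with exponent $\vartheta+\epsilon^2$ and $A=A_0$, and now put $A=A_0+1/\epsilon$. We may assume $K\le\Theta$, since otherwise $R\le K^{1/\epsilon^2}$ and the trivial bound suffices. Normalise $[f]_R=1$, and decompose $f=\sum f_T$ on $B_R$.

*Step 1: pigeonholing.* At a logarithmic cost, restrict the sum in (6) to a set $X$ with two properties. First, $\mathrm{Br}_Af\sim H$ on $X$. Second, if $E$ is the set of $R^{1/2}$-cubes meeting $X$, then each cube of $E$ contains $\sim\#X/\#E$ points of $X$. We must bound $\#X\,H^p$.

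*Step 2: two ends.* Divide $B_R$ into *blocks* of side $RL^{-10}$. For each tube $T$, list the cubes of $E$ within distance $K^2$ of it. Let $M'$ be a large multiple of the constant $M$ in $\mathrm K(\kappa,\frac12)$.

As long as some block contains more than a fraction $1/M'$ of the current list, remove its cubes from the list and call that block *related* to $T$. The list shrinks geometrically, so $T$ is related to $O(\log R)$ blocks. Let $N(T)$ be the length of the final list.

For a block $B$, let $f_B$ be the sum of the packets related to $B$. For $N\in\{1,L,L^2,\dots\}$, let $g_{B,N}$ be the sum of the packets whose final list has a cube in $B$ and for which $N\le N(T)<LN$. All other packets are negligible near $X\cap B$. By (3), each $\mathbf x\in X\cap B$ satisfies
$$\mathrm{Br}_{A_0}f_B(\mathbf x)\gtrsim H\qquad\text{or}\qquad\mathrm{Br}_1g_{B,N}(\mathbf x)\gtrsim_\epsilon H\ \text{ for some }N.$$

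Suppose the first alternative holds on at least half of $X$. We have $\sum_B\|f_B\|_2^2\lesssim\log R\,\|f\|_2^2$ and $[f_B]_{RL^{-10}}\lesssim1$. Applying (6) on each block gives
$$\#X\,H^p\lesssim K^CR^{(1-10\epsilon)(\vartheta+\epsilon^2)}\log R\,\|f\|_2^2. \tag{7}$$
From now on, assume that the second alternative holds on at least half of $X$.

*Step 3: fixing the plane.* Fix $B$ and $N$ that serve a proportion $\succeq1$ of $X$. Put $g=g_{B,N}$. Let $\mathsf m=\sum\|f_T\|_2^2$, summed over the packets of $g$. Then $\|g\|_2^2\lesssim\mathsf m\lesssim\|f\|_2^2$.

Split each $\psi_\tau$ smoothly into cutoffs on $L^{-10}$-caps. At each point $\mathbf x$ under consideration, choose successively such cutoffs $\psi_1,\dots,\psi_k$ and points $\xi_j\in\operatorname{supp}\psi_j$ with
$$(T^\lambda(g\psi_j))^*(\mathbf x)\succeq H.$$
At the $j$-th choice, use the definition of $\mathrm{Br}_1$ with a subspace containing the $j-1$ earlier directions. The $k$ directions then have wedge product $\gtrsim K^{-k}$.

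There are $\preceq1$ tuples of cutoffs, so we may fix one. Directions vary by $O(L^{-10})$ across $B$ and across each small cap. We are therefore in the setting of Lemma 11.

Keep at most one point in each level-$i_0$ box, and then pigeonhole from the lowest level upwards. We obtain $X'\subset X$ with $\#X'\succeq\#X$, and numbers $P_i,F_i$ with the following property. Each occupied level-$(i+1)$ box has $\sim P_i$ occupied fibres, and each of these has $\sim F_i$ occupied boxes. Put
$$P=\prod P_i,\qquad F=\prod F_i,\qquad S=\#X\,H^2/\mathsf m .$$

*Step 4: four inequalities.* An occupied level-$i_1$ box contains $\gtrsim_\epsilon PF$ points and meets $O(1)$ cubes of $E$. Hence
$$PF\preceq\#X/\#E. \tag{8}$$

The function $u=T^\lambda(g\psi_1)$ has essentially bounded Fourier support, so $u^*(\mathbf x)^2\lesssim\int_{B(\mathbf x,2\Theta^2)}|u|^2$. The $2\Theta^2$-neighbourhood of $X'$ satisfies the hypothesis of Proposition 10 with covering numbers $\lessapprox P_i$. Hence
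$$S^{q}\preceq RP. \tag{9}$$

For a cube $Q\in E$ in $B$, let $g_Q$ be the sum of the packets of $g$ that pass within $K^2$ of $Q$. None of these is related to $B$, so $\sum_Q\|g_Q\|_2^2\lesssim LN\mathsf m$. Apply Lemma 11 to the functions $g_Q\psi_j$ on each of the $\preceq1$ level-$i_1$ boxes meeting $Q$, and sum over $Q$. Since $F_i\le L^k$, we get
$$S\preceq F^{1/k}N\le R^{1/2}N. \tag{10}$$

Finally, the packets of $g$ in any one $R^{-1/2}$-cap contribute $O(R^{-d/2})$ to $\mathsf m$. Choose one packet from each occupied cap. Rescale by $1/R$, and thin out to a separated family of $\delta$-tubes with $\delta\sim\Theta R^{-1/2}$. This family satisfies $\mathsf m\preceq\sum|T|$.

Shade each tube by the cubes in its final list. The shading has density $\gtrapprox NR^{-1/2}$ and is $(L^{-10},M)$-two-ends. Its union has measure at most $R^{-n/2}\#E$. So $\mathrm K(\kappa,\frac12)$ gives
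$$\mathsf m\preceq R^{C_0+\kappa n/2-n/4}N^{-n/2}\,\#E. \tag{11}$$

*Step 5: conclusion.* By (8), (9) and (10),
$$S^{q+k}\preceq RN^k\,\#X/\#E.$$
Substitute $\#X=S\mathsf m/H^2$ and use (11). Since $q+k-1=\frac{n+k}2$,
$$S^{(n+k)/2}H^2\preceq R^{C_0+1+\kappa n/2-n/4}N^{k-n/2}.$$
Now $k\le n/2$, and $N\succeq SR^{-1/2}$ by (10). Therefore
$$S^{n-k/2}H^2\preceq R^{C_0+1+(\kappa n-k)/2}\le1 .$$
As $p-2=2/(n-k/2)$, this says $SH^{p-2}\preceq1$. Hence
$$\#X\,H^p=SH^{p-2}\,\mathsf m\lesssim R^{C\epsilon}\|f\|_2^2, \tag{12}$$
with $C$ depending only on $n$.

For small $\epsilon$, both (7) and (12) give (6) with an exponent below $\vartheta$. This is a contradiction, so $\vartheta=0$. ∎

**Proof of Theorems 1 and 2.** For large $n$, apply Theorem 12 with $k=\lceil\kappa n+2C_0+2\rceil$. It gives (1) for
$$p>2+\frac4{(2-\kappa)n}+O(n^{-2}).$$
Corollary 6 gives $\frac4{2-\kappa}=2.52793\ldots<2.528$. Corollary 8 gives $\frac4{2-\kappa_*}=2.43771\ldots<2.438$. ∎

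## 6. Proof of Theorem 3

As in [B] and [GWZ], we build a compressed family of tubes. Here we compress two-parameter families into surfaces, and we match the width of the wave packets to their length.

Failure of Bourgain's condition is an open condition. So we may assume that it fails at a point $(0;\xi_*)$ where $a\ne0$, and choose coordinates in which $\partial_x\partial_\xi\phi$ is invertible there.

*A non-scalar matrix.* By (H2), nearby curves can be parametrised by their position $y$ and velocity $w$ at time $0$:
$$\gamma(t;y,w)=y+tw+t^2F(y,w,t),\qquad\xi=\Xi(y,w),$$
with $F$ smooth and $\Xi_w$ invertible. Put $M=\Xi_w^{-1}\Xi_y+F_w$, evaluated at $y=0$, $t=0$.

Let $P(t)$ be the derivative of $\gamma$ in $y$ with $\xi$ held fixed. Then $P(t)=\mathrm{Id}-t\,\Xi_w^{-1}\Xi_y+O(t^2)$. Let $J(t)=\partial_x\partial_\xi\phi$ along the curve. Differentiating $\partial_\xi\phi(\gamma,t;\xi)=\partial_\xi\phi(y,0;\xi)$ gives
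$$J(t)P(t)=J(0),\qquad J(t)\gamma_w+(\mathcal A(t)-\mathcal A(0))\Xi_w=0 .$$
Hence
$$-J(0)^{-1}(\mathcal A(t)-\mathcal A(0))\Xi_w=P(t)^{-1}\gamma_w=t\,\mathrm{Id}+t^2M+O(t^3).$$
Since Bourgain's condition fails, $M$ is not a scalar matrix. Choose a unit vector $e$ and a small ball $U$ of velocities on which $e$ and $Me$ are uniformly independent.

*Surfaces.* Let $\rho=\lambda^{-1/12}$. For $w\in U$ write
$$F(0,w+\alpha e,0)=F_0+\alpha F_1+\alpha^2F_2+O(|\alpha|^3).$$
For $|\alpha|\le\rho$ and $|b|\le\rho^3$, put
$$y'=be+b^2F_2,\qquad w'=w+\alpha e+bF_1+2\alpha bF_2 .$$
If $|t|\le\rho^2$, then $F(y',w',t)-F(0,w,t)=\alpha F_1+\alpha^2F_2+O(\rho^3)$. With $s=b+\alpha t$, it follows that
$$\gamma(t;y',w')=\gamma(t;0,w)+se+stF_1+s^2F_2+O(\rho^7).$$
So the $\rho^7$-neighbourhoods of all these arcs lie within $O(\rho^7)$ of one $\rho^2\times\rho^3$ surface patch. Their union $\Sigma_w$ has volume $\lesssim\rho^{5+7(n-2)}$.

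*Frequencies.* At $\alpha=b=0$, the derivatives of $\Xi(y',w')$ in $\alpha$ and $b$ are $\Xi_we$ and $\Xi_wMe$, which are independent. So these frequencies sweep out a $\rho\times\rho^3$ patch. Let $\Pi_w$ be its $\rho^5$-neighbourhood.

Fix $\xi$ in a small ball about $\xi_*$. By the implicit function theorem, the solutions $w$ of $\Xi(y',w')=\xi$ also sweep out a $\rho\times\rho^3$ patch as $(\alpha,b)$ varies. Thus a random $w\in U$ satisfies $\xi\in\Pi_w$ with probability $\gtrsim\rho^{4+5(n-3)}$.

Consequently, some choice of $O(\rho^{-4-5(n-3)})$ sets $\Pi_w$ covers a positive proportion of a maximal $10\rho^5$-separated subset of that ball. The corresponding sets $\Sigma_w$ have total volume $\lesssim\rho^{2n+2}$. Let $\Omega$ be their union, dilated by $\lambda$. With $r=\lambda\rho^2=\rho^{-10}$, we have
$$|\Omega|\lesssim r^{n-1/5}.$$

*Test functions.* We have found $\gtrsim r^{d/2}$ arcs, with initial points $y_\theta$ and $r^{-1/2}$-separated frequencies $\xi_\theta$. For a small constant $c$, let
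$$f_\theta(\xi)=e^{-i\lambda\phi(y_\theta,0;\xi)}\,1_{B(\xi_\theta,\,cr^{-1/2})}(\xi).$$
On the $\rho^7$-neighbourhood of the arc, the phase $\lambda[\phi(\mathbf x;\xi)-\phi(y_\theta,0;\xi)]$ has $\xi$-gradient $O(r^{1/2})$ at $\xi_\theta$, and Hessian $O(r)$. It therefore varies by $O(c)$ on the support of $f_\theta$. So $|T^\lambda f_\theta|\gtrsim r^{-d/2}$ on a subset of $\Omega$ of volume $\gtrsim r^{d/2+1}$.

For some choice of signs, $f=\sum\pm f_\theta$ satisfies $\|f\|_\infty\le1$ and $\int_\Omega|T^\lambda f|^2\gtrsim r$. For $p\ge2$, Hölder's inequality gives
$$r\lesssim r^{(n-\frac15)(1-\frac2p)}\|T^\lambda f\|_p^2 .$$
A uniform bound thus forces $(n-\frac15)(1-\frac2p)\ge1$, that is, $p\ge\frac{10n-2}{5n-6}$. Exponents $p<2$ are excluded by interpolation with $p=\infty$. ∎

## References

[B] J. Bourgain, *$L^p$-estimates for oscillatory integrals in several variables*, Geom. Funct. Anal. 1 (1991).

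[CIW] A. Carbery, M. Iliopoulou, H. Wang, *Some sharp inequalities of Mizohata–Takeuchi-type*, arXiv:2302.11877.

[G1] L. Guth, *A short proof of the multilinear Kakeya inequality*, Math. Proc. Cambridge Philos. Soc. 158 (2015).

[G2] L. Guth, *Restriction estimates using polynomial partitioning II*, Acta Math. 221 (2018).

[GHI] L. Guth, J. Hickman, M. Iliopoulou, *Sharp estimates for oscillatory integral operators via polynomial partitioning*, Acta Math. 223 (2019).

[GIOW] L. Guth, A. Iosevich, Y. Ou, H. Wang, *On Falconer's distance set problem in the plane*, Invent. Math. 219 (2020).

[GWZ] S. Guo, H. Wang, R. Zhang, *A dichotomy for Hörmander-type oscillatory integral operators*, Invent. Math. 238 (2024).

[HRZ] J. Hickman, K. Rogers, R. Zhang, *Improved bounds for the Kakeya maximal conjecture in higher dimensions*, Amer. J. Math. 144 (2022).

[N] A. Nadjimzadah, *Bourgain's condition, sticky Kakeya, and new examples*, arXiv:2511.10918.

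[O] OpenAI, manuscript on local smoothing for the Euclidean wave equation in every dimension (2026), as described in [XW, §1.1].

[T] T. Tao, *The Bochner–Riesz conjecture implies the restriction conjecture*, Duke Math. J. 96 (1999).

[WW] H. Wang, S. Wu, *Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities*, arXiv:2411.08871.

[XW] X. Wang, *Restriction estimates using multilinear Kakeya*, arXiv:2610.17752.

[Z] J. Zahl, *New Kakeya estimates using Gromov's algebraic lemma*, Adv. Math. 380 (2021).
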